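\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\sB}{\mathscr{B}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\title{How an Overcharged Naked Singularity Survives a Self-Gravitating Scalar Field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The super-extremal Reissner-Nordstr\"om space-time contains a naked timelike singularity. Linear waves on it can be evolved by imposing a boundary condition at the singularity, but its stability under their gravitational back-reaction has remained open, even in spherical symmetry. Here, we settle this problem for the spherically symmetric Einstein-Maxwell-scalar field system with the Dirichlet condition at the singularity. We prove that data of any size have a unique evolution for all Bondi time. Whenever the total mass is below the charge, the solution converges at a polynomial rate to the original space-time, uniformly down to the singularity. All other solutions either do the same or approach the exterior of a Reissner-Nordstr\"om black hole. We also show that dispersion and sub-extremal collapse are both stable. Hence, on the whole space of data, every solution at the threshold of collapse approaches the extremal Reissner-Nordstr\"om exterior.

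\bigskip

\noindent{\bf Key words:} naked timelike singularity; nonlinear stability; Einstein-Maxwell-scalar field system; maximum principle; Bondi mass; extremal critical collapse.
\end{abstract}

\section{Introduction}

Whether a naked singularity can persist when it interacts with matter is an old question \cite{Pen69}. For a timelike singularity it is hard even to pose, since initial data do not determine the future. For test fields on a static background, the usual remedy is a boundary condition at the singularity, given by a self-adjoint extension of the spatial part of the wave operator \cite{Wal80,HM95}.

Stalker and Tahvildar-Zadeh \cite{STZ04} carried this out for the overcharged Reissner-Nordstr\"om space-time. With a view to the stability of this metric, they proved Morawetz and Strichartz estimates for spherically symmetric linear waves, using the Friedrichs extension. For the nonlinear problem, much is known about the black hole members of the family \cite{DR05,LO19,AKU24}. The recent work \cite{AKU26} also reaches super-extremal parameters, in a region that stays away from the singularity. As far as we know, neither well-posedness nor stability has been proved for the nonlinear problem with the singularity included.

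In this paper, we prove both. We consider the spherically symmetric Einstein-Maxwell equations with a neutral massless scalar field $\phi$,
\begin{equation}\label{EMSF}
\begin{gathered}
R_{\mu\nu}=2\partial_\mu\phi\,\partial_\nu\phi+2\mathbf F_{\mu\alpha}\mathbf F_\nu{}^\alpha-\tfrac12 g_{\mu\nu}\mathbf F_{\alpha\beta}\mathbf F^{\alpha\beta},\\
\mathrm d\mathbf F=0,\qquad \nabla_\mu\mathbf F^{\mu\nu}=0,\qquad \Box_g\phi=0 .
\end{gathered}
\end{equation}
The charge $Q\neq0$ is a constant, and we choose the unit of length such that $|Q|=1$. The Reissner-Nordstr\"om (RN) metric of mass $\mu$ is then
\begin{equation}
-D_\mu(r)\dd u^2-2\dd u\dd r+r^2\dd\omega^2,\qquad D_\mu(r):=1-\frac{2\mu}{r}+\frac1{r^2},
\end{equation}
with $\mathrm d\omega^2$ the metric of the unit sphere. For $\mu\ge1$, it describes a black hole of radius $r_+(\mu):=\mu+\sqrt{\mu^2-1}$, which is extremal if $\mu=1$. For $\mu<1$, the singularity at $r=0$ is naked, and we put $r_+(\mu):=0$.

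The physical picture is that of a point charge with a fixed bare mass
\begin{equation}
m<1
\end{equation}
(negative values are allowed), surrounded by scalar radiation. The radiation curves space-time and is reflected by the singularity. It may escape to infinity, or it may stay and cover the singularity.

\subsection{Description of the Main Results}

\subsubsection{Global Evolution and Stability}

Theorem~\ref{thm1} says that the problem is globally well posed, with no smallness assumption. In particular, a distant observer never sees a new singularity. Theorem~\ref{thm2} says that the naked singularity is asymptotically stable for every $m<1$. Its basin of attraction contains \emph{all} data with Bondi mass less than $1$.

\subsubsection{The Threshold of Collapse}

Theorem~\ref{thm3} describes the space of all data. The possible final masses are exactly $m$ and the numbers $\geq1$. The data with final mass $m$ form an open set, and so do the data with final mass $>1$. Thus, every continuous family of data leading from dispersion to collapse contains a solution whose final mass is exactly extremal. Table~\ref{tab} compares our setting with the closest earlier ones.

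\begin{table}[h]
\centering
\begin{tabular}{|r|c|c|c|}
\hline
&\cite{STZ04}&\cite{AKU26}&here\\\hline\hline
back-reaction&no&yes&yes\\\hline
singularity included&yes&no&yes\\\hline
scalar field&test field&small&any size\\\hline
without collapse&all times, $m<\frac12$&finite Bondi time&all times, $m<1$\\\hline
\end{tabular}
\caption{Spherically symmetric scalar fields and super-extremal RN.}
\label{tab}
\end{table}

\subsection{Structure of the Paper}

Section~\ref{sec:back} gives the context and the field equations, and Section~\ref{sec:res} the precise statements. Section~\ref{sec:prep} develops a maximum principle at the singularity. Theorems~\ref{thm1}, \ref{thm2}, and~\ref{thm3} are proved in Sections~\ref{sec:pf1}, \ref{sec:pf2}, and~\ref{sec:pf3}. Section~\ref{sec:concl} lists remaining questions. Appendix~\ref{app} checks that our reduced system implies all of \eqref{EMSF}.

\section{Motivation, Significance, and Background}\label{sec:back}

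\subsection{Naked Singularities}

Cosmic censorship concerns singularities that form from regular data. For the stability theory of those, see \cite{Chr99,Zhe26}. Our singularity is present from the start: as the field is neutral, a solution with $Q\ne0$ cannot have a regular center. Hioki and Harada \cite{HH19} showed that such a singularity can be covered by a thin shell of charged dust, and they left the treatment of a matter field as a task for the future.

Spherical symmetry is a real restriction. Dotti, Gleiser, and Pullin \cite{DGP07} found growing non-spherical modes of the linearized Einstein-Maxwell equations on this background, and we make no claim outside of symmetry.

\subsection{Critical Collapse}

For $Q=0$, numerical work starting with Choptuik \cite{Cho93} indicates that the threshold of black hole formation consists of naked singularities and is approached by arbitrarily small black holes. Kehle and Unger \cite{KU24} constructed families of charged Vlasov solutions whose critical member is instead an extremal black hole, and they conjectured that this is a stable phenomenon. For the system \eqref{EMSF}, Angelopoulos, Kehle, and Unger \cite{AKU26} proved that near RN, the threshold is a $C^1$ hypersurface of asymptotically extremal black holes. Their non-collapsing solutions end at a finite Bondi time because the data run out. By including the singularity, we can follow non-collapsing solutions forever, and we can treat large data.

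\subsection{On the Method}

We use Christodoulou's formulation in Bondi coordinates \cite{Chr86}. The central observation is that gravity is repulsive near the point charge, and that this makes his evolution equation order preserving there. The singular terms can then be controlled by explicit barriers.

For $Q=0$, convergence to the Schwarzschild metric outside the final horizon radius is due to Christodoulou \cite{Chr87}. Our proof of convergence follows the principle that a solution which does not radiate is static, familiar from the work of Duyckaerts, Kenig, and Merle \cite{DKM13}. The static solutions with scalar charge \cite{Penn69} are then excluded by the boundary condition.

The stability of sub-extremal collapse is usually deduced from trapped surfaces behind the horizon \cite{Daf05}. We argue in the exterior instead, with a time-averaged inequality in the spirit of Buchdahl's bound \cite{Buc59}. Our collapsing data are thin pulses, as in \cite{Chr91}. The proofs below do not rely on the results of these papers.

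\subsection{The Field Equations in Bondi Coordinates}

We write the metric as
\begin{equation}
g=-e^{\beta}G\dd u^2-2e^\beta\dd u\dd r+r^2\dd\omega^2,\qquad G=e^\beta D,\qquad D=D_{\varpi}(r),
\end{equation}
with functions $\beta(u,r)$ and $\varpi(u,r)$, and we take $\mathbf F=\pm r^{-2}e^\beta\,\mathrm du\wedge\mathrm dr$. Subscripts $u,r$ denote partial derivatives. By $D'$ and $D''$ we mean the $r$-derivatives of $D_\mu(r)$ at fixed $\mu$, evaluated at $\mu=\varpi$. With $\bar f(r):=r^{-1}\int_0^r f$, the scalar field is encoded in one function $h$ by
\begin{equation}
\phi=\bar h,\qquad \psi:=r\phi=\int_0^r h,\qquad p:=\phi_r=\frac{h-\bar h}{r}.
\end{equation}
On each cone $u=\mathrm{const.}$, the function $h$ determines the metric through
\begin{equation}\label{constr}
\beta_r=rp^2,\quad \beta(u,\infty)=0,\qquad\qquad \varpi_r=\tfrac12r^2Dp^2,\quad \varpi(u,0)=m .
\end{equation}
The normalization of $\beta$ makes $u$ the Bondi time. From \eqref{constr} one computes
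\begin{equation}\label{ids}
(e^\beta\varpi)_r=\tfrac12e^\beta(1+r^2)p^2,\qquad G_r=e^\beta D',\qquad (rG)_r=e^\beta(1-r^{-2}).
\end{equation}
The wave equation reads $2rh_u=(r^2Gp)_r$, that is,
\begin{equation}\label{wave}
h_u=\cN_hh,\qquad\text{where}\quad \cN_kf:=\tfrac12Gf_r+\tfrac12G_r(f-\bar f)
\end{equation}
with $G$ computed from $k$. By a \emph{ray} we mean an ingoing radial light ray, i.e., a solution of $\mathrm dr/\mathrm du=-G/2$. Total derivatives of functions of $(u,r)$ are taken along rays. The Bondi mass and the radiation field are
\begin{equation}
M(u):=\varpi(u,\infty),\qquad \Phi(u):=\psi(u,\infty).
\end{equation}

\section{Main Results}\label{sec:res}

Fix $m<1$. All constants may depend on $m$. We use the weights
\begin{equation}
w_0=\frac{r^{1/2}}{(1+r)^{5/2}},\qquad w_1=\frac{r}{(1+\sqrt r)^{6}}\le w_0,\qquad w_2=\frac1{(1+r)^3},
\end{equation}
and the norms $\|f\|_j:=\sup|f|/w_j$ and $\|f\|:=\|f\|_1+\|f_r\|_2$. The set of \emph{admissible data} is
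\begin{equation}
\sA:=\bigl\{h_0\in C^1(0,\infty):\ \|h_0\|<\infty,\ \ D>0,\ \ \|\cN_{h_0}h_0\|_0<\infty\bigr\},
\end{equation}
with the topology given by $\|\cdot\|$. The condition $D>0$ says that the initial cone has no trapped or marginally trapped sphere. The last condition is a compatibility condition at $r=0$. By Lemma~\ref{lem:coeff} below, $\sA$ contains all of $C^1_c(1,\infty)$, as well as every $h_0\in C_c^1(0,\infty)$ with $\|h_0\|$ small.

A \emph{solution} is a $C^1$ function $h(u,r)$, $r>0$, that satisfies \eqref{constr}, \eqref{wave}, and $D>0$, and for which $\|h(u)\|+\|h_u(u)\|_0$ is locally bounded in $u$. In particular, $h(u)\in\sA$, and the Dirichlet condition $\phi(u,0)=0$ holds.

\subsection{Global Evolution and Stability}

\begin{theorem}[Global evolution]\label{thm1}
Let $h_0\in\sA$.
\begin{enumerate}
\item There is a unique solution with $h(0)=h_0$, and it exists for all $u\ge0$. The corresponding $(g,\mathbf F,\phi)$ solves \eqref{EMSF}.
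\item The Bondi mass obeys $M'=-(\Phi')^2$ and has a limit $M_\infty\ge m$.
\item For every $T$, the functions $\beta$ and $\varpi$ on $[0,T]\times(0,\infty)$ depend continuously on $h_0$ in the supremum norm.
\end{enumerate}
\end{theorem}

\begin{theorem}[Final state and asymptotic stability]\label{thm2}
Let $h_0\in\sA$.
\begin{enumerate}
\item For every $\rho>r_+(M_\infty)$,
\begin{equation}
\lim_{u\to\infty}\ \sup_{r\ge\rho}\ \bigl(r|\phi|+|\phi_r|+|\beta|+|\varpi-M_\infty|\bigr)=0 .
\end{equation}
\item If $M(0)\le\mu<1$, then $\|h(u)\|_1\le C(\mu)\|h_0\|$ for all $u\geq0$.
\item If $M_\infty<1$, in particular if $M(0)<1$, then $M_\infty=m$. Moreover, there is $C=C(h_0)$ such that for all $u\ge0$ and all $r>0$,
\begin{equation}\label{rates}
(1+r)|\phi|+|\phi_r|\le\frac{C}{1+u},\qquad |\beta|+|\varpi-m|\le\frac{C}{(1+u)^2}.
\end{equation}
\end{enumerate}
\end{theorem}

\begin{remark}[The boundary condition]
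Since $r^2D\to1$ as $r\to0$, the energy $\int r^2D\phi_r^2\dd r$ controls the boundary value of $\phi$. For spherical waves, the Dirichlet condition is therefore the one selected by the Friedrichs extension in \cite{STZ04}. By \eqref{massu} below, it lets no mass flow into the singularity, which is why $m$ can be kept constant.
\end{remark}

\subsection{The Threshold of Collapse}

By Theorem~\ref{thm2}, $\sA$ is the disjoint union of
\begin{equation}
\sD:=\{M_\infty=m\},\qquad \sE:=\{M_\infty=1\},\qquad \sB:=\{M_\infty>1\}.
\end{equation}

\begin{theorem}[The threshold is extremal]\label{thm3}
\leavevmode
\begin{enumerate}
\item $\sD$ and $\sB$ are open in $\sA$. Hence their boundaries lie in $\sE$, and every continuous path from $\sD$ to $\sB$ meets $\sE$.
\item If $h_0\in\sB$ and $a<r_+(M_\infty)$, then some ray stays in $\{r>a\}$ for all $u\geq0$.
\item The restriction of $M_\infty$ to $\sE\cup\sB$ is continuous.
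\item The range of $M_\infty$ is exactly $\{m\}\cup[1,\infty)$. Every value is attained by data in $C_c^\infty(1,\infty)$.
\end{enumerate}
\end{theorem}

\begin{remark}[Event horizon]
By Raychaudhuri's equation, $r$ is a concave, strictly decreasing function of the affine parameter along a ray. So the ray in item 2 leaves the region visible from infinity after a finite affine length, at a positive radius. In this sense, data in $\sB$ form a black hole. We do not construct its interior.
\end{remark}

\begin{remark}[Comparison to \cite{AKU26}]\label{rem:AKU}
Theorem~\ref{thm3} is global in the space of data, but near RN, \cite{AKU26} gives much finer information. For data in $\sE$, we prove convergence to extremal RN in $\{r>1\}$. We do not prove that these solutions have an event horizon, nor that $\sE$ is a hypersurface.
\end{remark}

\section{Preparation of Proofs: A Maximum Principle at the Singularity}\label{sec:prep}

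\subsection{The Coefficients}

\begin{lemma}[Bounds on the metric]\label{lem:coeff}
Let $k,\tilde k$ be continuous on $(0,\infty)$ with $\|k\|_1,\|\tilde k\|_1\le K$, and compute the metric functions from them by \eqref{constr}.
\begin{enumerate}
\item $-CK^2\le\beta\le0$ and $|G_r|+r|G_{rr}|\le C_K(r^{-2}+r^{-3})$.
\item $D>0$ everywhere if and only if $\varpi(1)<1$. In that case, $\varpi$ is nondecreasing, $m\le\varpi\le M\le m+CK^2$, and $0<G\le D\le D_m$.
\item $|\beta-\tilde\beta|+|\varpi-\tilde\varpi|\le C_K\|k-\tilde k\|_0$, and
\begin{equation}\label{Nbounds}
|\cN_kf|\le C_K\|f\|\,r^{-2},\qquad |\cN_kf-\cN_{\tilde k}f|\le C_K\|f\|\,\|k-\tilde k\|_0\,r^{-2}.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
We have $|p|\le CK(1+r)^{-2}$. This bounds $\beta$ and, by \eqref{ids}, also $\varpi$ and $G_r$. Since $G_{rr}=e^\beta\bigl(D''+(1-r^{-2})p^2\bigr)$, item 1 follows.

By \eqref{ids}, $rG$ is minimal at $r=1$, where $D=2-2\varpi$. This and \eqref{constr} give item 2.

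Finally, $|p-\tilde p|\le C\|k-\tilde k\|_0\,r^{-1/2}(1+r)^{-3/2}$, so that
\[
\int_0^\infty(1+r^2)|p^2-\tilde p^2|\dd r\le C_K\|k-\tilde k\|_0 .
\]
This controls the differences of $\beta$ and of $e^\beta\varpi$. Hence $|G-\tilde G|$ and $|G_r-\tilde G_r|$ are at most $C_K\|k-\tilde k\|_0$ times $1+r^{-2}$ and $r^{-2}+r^{-3}$, respectively. As $|f-\bar f|\le C\|f\|\,r(1+r)^{-2}$, we obtain \eqref{Nbounds}.
\end{proof}

\subsection{Barriers}

For the rest of this section, fix a continuous function $k$ on $[0,T]\times(0,\infty)$ with $\|k(u)\|_1\le K$, $D>0$, and $M(u)\le\mu$. The linear equation $f_u=\cN_kf+F$ can be written as
\begin{equation}\label{lin}
\cL f=-\tfrac12G_r\bar f+F,\qquad \cL f:=f_u-\tfrac12(Gf)_r=\frac{\mathrm df}{\mathrm du}-\tfrac12G_rf .
\end{equation}
For continuous $f$, we read \eqref{lin} as an equation along rays. Towards the past, rays move outward with speed at most $D_m/2$, so they all reach $u=0$. By integration along them, if $\cL f\ge0$ in a region and $f\ge0$ where the rays enter it, then $f\ge0$ in that region.

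\begin{lemma}[Barriers]\label{lem:bar}
There is $r_0\in(0,1)$, depending only on $m$, such that for $r\le r_0$ we have $G_r\le-e^\beta r^{-3}$ and
\begin{equation}\label{bar}
\tfrac9{10}\cL w_0\ge\tfrac12|G_r|\bar w_0,\qquad \cL w_1\ge\tfrac12|G_r|\bar w_1+\tfrac12e^\beta r^{-3/2}.
\end{equation}
For $\Lambda\ge\Lambda_0(\mu)$, the functions $W_j:=e^{\Lambda u}w_j$ satisfy, for all $r>0$,
\begin{equation}\label{Bar}
\tfrac9{10}\cL W_0\ge\tfrac12|G_r|\overline W_0,\qquad \cL W_1\ge\tfrac12|G_r|\overline W_1 .
\end{equation}
Given $\eps>0$, we also have $\eps\cL W_0\ge e^{\Lambda u}r^{-2}$ for $\Lambda\ge\Lambda_1(\eps,K)$.
\end{lemma}

\begin{proof}
For $r\le1$ we have $m\le\varpi<1$. Thus $G=e^\beta r^{-2}(1+O(r))$ and $G_r=-2e^\beta r^{-3}(1+O(r))$, with constants depending only on $m$. For $w=r^a$, it follows that
\begin{equation}
\cL w=e^\beta r^{a-3}\Bigl(1-\frac a2+O(r)\Bigr),\qquad \tfrac12|G_r|\bar w=e^\beta r^{a-3}\Bigl(\frac1{1+a}+O(r)\Bigr).
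\end{equation}
The two leading coefficients are $(\frac34,\frac23)$ for $a=\frac12$, $(\frac12,\frac12)$ for $a=1$, and $(\frac14,\frac25)$ for $a=\frac32$. Now $w_0=r^{1/2}+O(r^{3/2})$ and $w_1=r-6r^{3/2}+O(r^2)$, and these expansions can be differentiated. Since $\frac9{10}\cdot\frac34>\frac23$ and $-6(\frac14-\frac25)>\frac12$, we get \eqref{bar}, and also $\cL w_0\ge\frac12e^\beta r^{-5/2}$, for small $r$.

For $r\ge r_0$, we have $G\le C$, $|G_r|\le C(\mu)r^{-2}$, $\bar w_j\le C/r$, and $w_j\geq r^{-2}/C$ for $j=0,1$. So $|\cL w_j|+|G_r|\bar w_j\le C(\mu)w_j$ there. The remaining claims follow from $\cL W_j=e^{\Lambda u}(\Lambda w_j+\cL w_j)$ and $\beta\ge-CK^2$.
\end{proof}

\subsection{The Linear Problem}

We abbreviate $[f]:=\sup_{0\le u\le T}e^{-\Lambda u}\|f(u)\|_0$.

\begin{lemma}[Linear evolution]\label{lem:lin}
Let $f_0$ and $F=F_1+F_2$ be continuous, and let $\Lambda\ge\max\{\Lambda_0(\mu),\Lambda_1(\eps,K)\}$.
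\begin{enumerate}
\item If the right-hand side of \eqref{linest} is finite, then \eqref{lin} has a unique continuous solution with $f(0)=f_0$ and $[f]<\infty$, and
\begin{equation}\label{linest}
[f]\le10\Bigl(\|f_0\|_0+T\sup_u\|F_1\|_0+\eps\sup_{u,r}e^{-\Lambda u}r^2|F_2|\Bigr).
\end{equation}
\end{enumerate}
In the following items, $F=0$.
\begin{enumerate}\setcounter{enumi}{1}
\item $\|f(u)\|_1\le e^{\Lambda_0(\mu)u}\|f_0\|_1$. If $f_0$ vanishes on $(0,R]$, then $f$ vanishes between the singularity and the ray starting at $(0,R)$.
\item If $f_0\in C^1$, then $f\in C^1$ and $\|f(u)\|\le C(K,T)\|f_0\|$.
\item Let $W\geq0$ satisfy $\cL W\ge\frac12|G_r|\overline W$ on $[u_1,u_2]\times(0,r_0]$. If $|f|\le W$ at $u=u_1$ and at $r=r_0$, then $|f|\le W$ on this strip.
\end{enumerate}
\end{lemma}

\begin{proof}
Define $\mathcal Tf$ by $\cL(\mathcal Tf)=-\frac12G_r\bar f+F$ and $(\mathcal Tf)(0)=f_0$. By Lemma~\ref{lem:bar} and $\cL(uW_0)\ge w_0$, comparison along rays gives
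\[
[\mathcal Tf]\le\tfrac9{10}[f]+\|f_0\|_0+T\sup\|F_1\|_0+\eps\sup e^{-\Lambda u}r^2|F_2| .
\]
In the same way, $\mathcal T$ is a contraction with constant $\frac9{10}$. This proves item 1.

For $F=0$, the map $\mathcal T$ preserves the closed set $\{|f|\le\|f_0\|_1e^{\Lambda_0u}w_1\}$ by \eqref{Bar}. It also preserves the stated vanishing, because rays do not cross. This proves item 2.

The functions $G$, $G_r$, and $\bar f$ have continuous $r$-derivatives. So $f=\mathcal Tf$ is $C^1$ if $f_0$ is, and $q:=f_r$ satisfies
\[
\frac{\mathrm dq}{\mathrm du}-G_rq=(rG_{rr}-G_r)\frac{f-\bar f}{2r}.
\]
By Lemma~\ref{lem:coeff} and item 2, the right-hand side is bounded in modulus by $C(K,T)\|f_0\|_1r^{-3}$. On the other hand, $w_2$ is decreasing, so for $\lambda=\lambda(K)$ large,
\[
\Bigl(\frac{\mathrm d}{\mathrm du}-G_r\Bigr)(e^{\lambda u}w_2)\ge e^{\lambda u}(\lambda-G_r)w_2\ge r^{-3}/C_K .
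\]
Comparison proves item 3.

For item 4, put $z=\pm f-W$ and $S=\sup\max\{z,0\}/w_0<\infty$, the supremum being over the strip. Since $G_r<0$ there, $\cL z\le\frac12|G_r|\bar z\le\frac9{10}S\,\cL w_0$. Thus $z\le\frac9{10}Sw_0$, which forces $S=0$.
\end{proof}

\section{Constructing the Evolution: Proof of Theorem~\ref{thm1}}\label{sec:pf1}

\subsection{Local Existence and Uniqueness}

Let $K=2\|h_0\|+1$. By Lemma~\ref{lem:coeff}, there is $\eta>0$ such that the conditions
\begin{equation}\label{ball}
\|k(u)\|_1\le K,\qquad \|k(u)-h_0\|_0\le\eta
\end{equation}
imply $D>0$. The continuous functions $k$ on $[0,T]\times(0,\infty)$ obeying \eqref{ball} form a complete metric space under $[\,\cdot\,]$. Map $k$ to the solution of $f_u=\cN_kf$, $f(0)=h_0$. For $T\le1$, Lemma~\ref{lem:lin} gives $\|f(u)\|\le C_K$.

The function $f-h_0$ solves \eqref{lin} with $F=\cN_kh_0$. If $\tilde f$ is the image of $\tilde k$, then $f-\tilde f$ solves \eqref{lin} with $F=(\cN_k-\cN_{\tilde k})\tilde f$. By \eqref{Nbounds} and \eqref{linest},
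\[
[f-h_0]\le C_K\eps,\qquad [f-\tilde f]\le C_K\eps\,[k-\tilde k].
\]
Choose $\eps$ small, then $\Lambda$ as in Lemma~\ref{lem:lin}, and then $T$ with $e^{\Lambda T}\le2$. The map preserves \eqref{ball} and is a contraction. Its fixed point $h$ is $C^1$ and solves \eqref{wave}. The time $T$ depends only on an upper bound for $\|h_0\|$ and a lower bound for $D(0,1)$.

The same difference estimate applies to any two $C^1$ solutions of \eqref{wave} on any interval $[0,T]$ with $D>0$ and $\|h(u)\|,\|\tilde h(u)\|\le K$. It gives
\begin{equation}\label{diff}
\|h(u)-\tilde h(u)\|_0\le C(K,T)\,\|h(0)-\tilde h(0)\|_0 ,
\end{equation}
and thus uniqueness.

It remains to bound $\|h_u\|_0$. The function $h-h_0$ solves \eqref{lin} with $k=h$, $F_1=\cN_{h_0}h_0$, and $F_2=(\cN_h-\cN_{h_0})h_0$. Apply \eqref{linest} on $[0,s]$ and absorb the $F_2$ term. By the compatibility condition, this gives $\|h(s)-h_0\|_0\le Cs$. Now \eqref{diff}, applied to $h$ and $h(\cdot+s)$, shows that $\|h_u(u)\|_0\le C$.

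\subsection{The Mass Balance}

Since $|h_u|\le Cw_0$, we may differentiate the integrals defining $\psi$, $\Phi$, $\beta$, and $e^\beta\varpi$ with respect to $u$. We find that $\phi_u$ and $\varpi_u$ tend to $0$ as $r\to0$. From \eqref{constr}, $(e^\beta\varpi_u)_r=r^2Gpp_u$. The wave equation gives
\[
\bigl(r^2Gp\,\phi_u-\psi_u^2\bigr)_r=2rh_u\phi_u+r^2Gpp_u-2\psi_uh_u=r^2Gpp_u .
\]
Both differentiated quantities vanish at $r=0$, so they are equal:
\begin{equation}\label{massu}
\varpi_u=r^2e^{-\beta}\phi_u(Gp-\phi_u).
\end{equation}
Letting $r\to\infty$ gives $M'=-(\Phi')^2$. As shown in Appendix~\ref{app}, \eqref{massu} also completes the system \eqref{EMSF}.

It is convenient to introduce $y:=p-2\phi_u/G$, which is $\mathrm d\phi/\mathrm dr$ along rays. Then \eqref{massu} becomes
\begin{equation}\label{massy}
\varpi_u=\tfrac14r^2DG(p^2-y^2),\qquad \frac{\mathrm d\varpi}{\mathrm du}=-r^2e^{-\beta}\Bigl(\frac{\mathrm d\phi}{\mathrm du}\Bigr)^2\le0,
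\end{equation}
and the wave equation takes either of the forms
\begin{equation}\label{py}
2p_u-(Gp)_r=\frac{G(p+y)}r,\qquad (Gy)_r=-\frac{G(p+y)}r .
\end{equation}

\subsection{Global Existence}

Consider a solution on $[0,T)$ with $T<\infty$. Since $M(u)\le M(0)$, Lemma~\ref{lem:lin} gives $\|h(u)\|_1\le e^{\Lambda_0(M(0))T}\|h_0\|_1$, and then a bound on $\|h(u)\|$ in terms of $T$ and $\|h_0\|$. Moreover, by \eqref{massy},
\[
\frac{\mathrm dD}{\mathrm du}=-\tfrac12GD'-\frac2r\frac{\mathrm d\varpi}{\mathrm du}\ge-\tfrac12G_rD .
\]
For $r\ge1$ we have $G_r\le2|M(0)|$. Following the ray through $(u,1)$ to the past, we obtain
\[
D(u,1)\ge e^{-|M(0)|T}\inf_{r\ge1}D(0,r)>0 .
\]
So the local existence time starting from $h(u)$ is bounded below, and the solution extends beyond $T$. Item 3 of the theorem follows from the bound on $\|h(u)\|$, \eqref{diff}, and Lemma~\ref{lem:coeff}. \qed

\section{Late-Time Behavior: Proof of Theorem~\ref{thm2}}\label{sec:pf2}

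In this section, we use $r$ as the evolution parameter. The first two of the equations
\begin{equation}\label{side}
\psi_r=h,\qquad \varpi_r=\tfrac12D(h-\phi)^2,\qquad \frac{\mathrm dh}{\mathrm dr}=-\frac{D'}{D}(h-\phi)
\end{equation}
hold along the cones, and the third one along rays.

\subsection{Uniform Bounds Away from the Singularity}

\begin{lemma}[Exterior bounds]\label{lem:far}
Suppose that $M(0)\le\mu$, and that $D\ge\delta>0$ for all $u\ge0$ and $r\ge\rho>0$. Then in this region, with $C=C(\mu,\delta,\rho)$,
\begin{equation}
|\psi|+r|\psi-\Phi|+r^2|h|\le C\|h_0\|,\qquad r(M-\varpi)\le C\|h_0\|^2 .
\end{equation}
\end{lemma}

\begin{proof}
We have $\int_\rho^\infty r^2p^2\dd r\le2(M(0)-m)/\delta\le C\|h_0\|^2$. As $\phi$ vanishes at infinity, $|\phi|\le C\|h_0\|r^{-1/2}$. Since $|D'/D|\le Cr^{-2}$, integrating the last equation in \eqref{side} from the initial cone gives
\begin{equation}\label{duh}
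|h(u,r)|\le C|h_0(r_*)|+C\int_r^{r_*}\frac{|\psi|}{s^{3}}\dd s .
\end{equation}
Here, the integral is along the ray through $(u,r)$, and $r_*$ is the initial radius of that ray. Thus $|h|\le C\|h_0\|r^{-3/2}$, and hence $|\psi|\le C\|h_0\|$. Using \eqref{duh} again, $|h|\le C\|h_0\|r^{-2}$. The other bounds follow by integration.
\end{proof}

The hypothesis always holds with $\delta=\frac12$ and $\rho=R_0:=4\max\{1,M(0)\}$. If $M(0)\le\mu<1$, it holds for every $\rho>0$ with $\delta=\inf D_\mu$.

\subsection{No Radiation Implies No Scalar Field}

The next proposition will be used twice: without rescaling to get convergence, and with rescaling to get the rate.

\begin{prop}[Rigidity]\label{prop:rig}
Let $t_n\to\infty$. Let either $\eps_n=1$ for all $n$, or $0<\eps_n\to0$ and $M_\infty<1$. Suppose there is $C_1$ such that for all fixed $\ell>0$ and $R\ge R_0$, the bounds
\begin{equation}\label{H1}
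|\Phi|+R|\psi(u,R)-\Phi|+R^2|h(u,R)|\le C_1\eps_n,\qquad M-m\le C_1\eps_n^2
\end{equation}
hold for $u\in[t_n-\ell,t_n]$ when $n$ is large, and that
\begin{equation}\label{H2}
\int_{t_n-\ell}^{t_n}(\Phi')^2\dd u=o(\eps_n^2).
\end{equation}
Then at $u=t_n$, the functions $\psi/\eps_n$, $h/\eps_n$, and $\varpi-M_\infty$ tend to zero locally uniformly on $(r_+(M_\infty),\infty)$.
\end{prop}

\begin{proof}
It suffices to treat a subsequence along which $\Phi(t_n)/\eps_n$ has a limit $c$. Put $\sigma:=\lim\eps_n^2\in\{0,1\}$.

\emph{Step 1: A static solution.} Consider the ordinary differential equations
\begin{equation}\label{static}
r^2G\phi_r=-c,\qquad \beta_r=\sigma r\phi_r^2,\qquad \varpi_r=\tfrac\sigma2r^2D\phi_r^2,
\end{equation}
with $(\phi,\beta,\varpi)=(0,0,M_\infty)$ at infinity. In the variable $x=1/r$, they read $\phi_x=ce^{-\beta}/D$, $\beta_x=-\sigma x\phi_x^2$, $\varpi_x=-\frac\sigma2D\phi_x^2$, which is a regular system at $x=0$. We mark its solution by a superscript $s$, and we let $(r_c,\infty)$, $r_c\ge0$, be the maximal interval on which it exists with $D^s>0$. At infinity,
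\[
\psi^s=c+O(r^{-1}),\qquad h^s=O(r^{-2}),\qquad \varpi^s=M_\infty+O(r^{-1}).
\]
These functions satisfy \eqref{side} with a factor $\sigma$ on the right of the second equation. The functions $(\psi/\eps_n,h/\eps_n,\varpi)$ satisfy it with the factor $\eps_n^2$.

\emph{Step 2: Convergence to the static solution.} Fix $\rho>r_c$. Choose $\eta,\delta\in(0,\frac12)$ such that $D_\mu(r)\ge\delta$ whenever $r\ge\rho$ and $|\mu-\varpi^s(r)|\le\eta$. If $r\ge\rho$ and $D\ge\delta$ on $\{u\}\times[r,\infty)$, then \eqref{constr} gives
\[
G(u,r)\ge G_0:=\delta\exp\Bigl(-\frac{2(M(0)-m)}{\delta\rho}\Bigr).
\]
For $R>\max\{\rho,R_0\}$, consider the triangle
\[
\Delta_n:=\bigl\{\rho\le r\le R,\ \ t_n-3(r-\rho)/G_0\le u\le t_n\bigr\}.
\]
Let $N_n(r)$ be the maximum of
\[
|\psi/\eps_n-\psi^s|+r^{3/2}|h/\eps_n-h^s|+|\varpi-\varpi^s|
\]
over the section of $\Delta_n$ at radius $r$. It is continuous in $r$. By \eqref{H2} and the Cauchy-Schwarz inequality, $\Phi/\eps_n\to c$ uniformly on $\Delta_n$. So \eqref{H1} and Lemma~\ref{lem:far} give
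\begin{equation}\label{NR}
\limsup_{n\to\infty}N_n(R)\le CR^{-1/2}.
\end{equation}
In this step, constants do not depend on $R$ or $n$.

Suppose that $N_n\le\eta$ on $[r,R]$. Then $D\ge\delta$ and $G\ge G_0$ on the corresponding part of $\Delta_n$. From any point of that part, both the cone and the past-directed ray therefore stay in $\Delta_n$ until they reach radius $R$. We subtract the two versions of \eqref{side} along these curves. At radius $s$, we have $h^s-\phi^s=O(s^{-1})$, while $D'/D$ and its derivative with respect to $\varpi$ are $O(s^{-2})$. So the differences of the three right-hand sides are bounded by
\[
s^{-3/2}N_n(s),\qquad Cs^{-2}\bigl(N_n(s)+|\eps_n^2-\sigma|\bigr),\qquad Cs^{-3}N_n(s),
\]
respectively. It follows that
\[
N_n(r)\le3N_n(R)+C|\eps_n^2-\sigma|+C\int_r^Rs^{-3/2}N_n(s)\dd s .
\]
By Gronwall's inequality, $N_n(r)\le C\bigl(N_n(R)+|\eps_n^2-\sigma|\bigr)$. If $R$ and then $n$ are large, this is less than $\eta/2$ by \eqref{NR}, and by continuity the bound holds on all of $[\rho,R]$. Now let $n\to\infty$ and then $R\to\infty$. We conclude that at $u=t_n$, the triple $(\psi/\eps_n,h/\eps_n,\varpi)$ converges to $(\psi^s,h^s,\varpi^s)$ locally uniformly on $(r_c,\infty)$.

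\emph{Step 3: The boundary condition forces $c=0$.} Suppose $c\neq0$. We first show that $r_c=0$. For $\sigma=0$, this is clear from $\varpi^s=M_\infty<1$. For $\sigma=1$, \eqref{ids} and \eqref{static} give
\[
\Bigl(\frac1{rG^s}\Bigr)_r=-\frac{r-r^{-1}}{c^2}\,\bigl(e^{\beta^s}\bigr)_r .
\]
The function $e^{\beta^s}$ is monotone with values in $(0,1]$. So if $r_c>0$, then $1/G^s$ stays bounded as $r\searrow r_c$. Then $\phi^s_r$, $\beta^s$, and $\varpi^s$ stay bounded, and $D^s\ge G^s$ stays away from zero. This contradicts the maximality of the interval.

Thus $\phi^s$ is strictly monotone on $(0,\infty)$, and it vanishes at infinity. But for $r\le\frac12$, we have $\varpi<1$ and hence $r^2D\ge\frac14$, so that
\[
\phi(t_n,r)^2\le r\int_0^{1/2}p^2\dd s\le8r\,(M(t_n)-m)\le8C_1\eps_n^2\,r .
\]
Therefore $\phi^s$ also vanishes at $r=0$, a contradiction.

So $c=0$, which means $\phi^s=0$, $\varpi^s=M_\infty$, and $r_c=r_+(M_\infty)$.
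\end{proof}

\subsection{Convergence and Stability}

Take $\eps_n=1$. For any $t_n\to\infty$, \eqref{H1} holds by Lemma~\ref{lem:far}, and \eqref{H2} holds because $\int_0^\infty(\Phi')^2\dd u<\infty$. Proposition~\ref{prop:rig}, together with the bounds of Lemma~\ref{lem:far} at large $r$ and the formula $\beta=-\int_r^\infty(h-\phi)^2s^{-1}\dd s$, proves item 1.

If $M(0)\le\mu<1$, then Lemma~\ref{lem:far} gives $|h|\le C(\mu)\|h_0\|w_1$ for $r\ge r_0$. Item 4 of Lemma~\ref{lem:lin}, with $W$ a multiple of $w_1$, extends this to $r\le r_0$. This proves item 2.

Now let $M_\infty<1$. After a shift of $u$, we may assume $M(0)<1$. Then $|h|\le Cw_1$, and $h\to0$ pointwise by item 1. Since $w_1$ and $D_m(w_1+\bar w_1)^2$ are integrable, dominated convergence shows that the quantities
\begin{equation}\label{ZM}
Z(u):=\sup_r|\psi|\le\int_0^\infty|h|\dd r,\qquad M(u)-m\le\frac12\int_0^\infty D_m(h-\bar h)^2\dd r
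\end{equation}
tend to zero. In particular, $M_\infty=m$.

\subsection{The Rate of Decay}

We continue to assume $M(0)<1$. Put
\[
Y(t):=\max_{0\le u\le t}(1+u)Z(u),\qquad \eps(t):=\frac{1+Y(t)}{1+t}.
\]
We claim that for $t\ge1$ and $u\in[t/2,t]$,
\begin{equation}\label{star}
|h(u,r)|\le C\eps(t)\,w_1(r)+C(t+r)^{-2}\,\mathbf 1_{r\ge r_0}.
\end{equation}

First let $r\ge r_0$, and allow any $u\in[t/4,t]$. By item 2, $\beta$ is bounded, so $G$ is bounded below. Thus, on the part of the ray through $(u,r)$ before the time $u/2$, the radius is at least $r+u/C$. That part and the initial value contribute at most $C(t+r)^{-2}$ to \eqref{duh}, since $\psi$ is bounded. On the rest of the ray, $|\psi|\le8\eps(t)$. This proves \eqref{star} for $r\ge r_0$.

For $r\le r_0$, \eqref{bar} shows that $e^{-\gamma u}w_1$ satisfies the differential inequality in item 4 of Lemma~\ref{lem:lin} for some $\gamma>0$. Using the barrier $C\bigl(\eps(t)+e^{-\gamma(u-t/4)}\bigr)w_1$ on $[t/4,t]$, we obtain \eqref{star} there, too.

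The last term in \eqref{star} contributes $O(t^{-1})$ and $O(t^{-2})$, respectively, to the two integrals in \eqref{ZM}. Hence
\begin{equation}\label{ZM2}
Z(u)\le C\eps(t),\qquad M(u)-m\le C\eps(t)^2\qquad\text{for }u\in[t/2,t].
\end{equation}

Suppose that $Y$ is unbounded. Choose $t_n\to\infty$ with $(1+t_n)Z(t_n)=Y(t_n)\to\infty$, and set $\eps_n=\eps(t_n)$. Then
\[
Z(t_n)/\eps_n\to1,\qquad \eps_n\to0,\qquad t_n^{-1}=o(\eps_n).
\]
By \eqref{star} and \eqref{ZM2}, every sequence $s_n\in[2t_n/3,t_n]$ satisfies \eqref{H1}. If it also satisfies \eqref{H2}, then $h(s_n,\cdot)/\eps_n\to0$ pointwise by Proposition~\ref{prop:rig}. Applying dominated convergence to the part of $|h|$ bounded by $C\eps_nw_1$, we then get from \eqref{ZM} and \eqref{star} that
\begin{equation}\label{small}
Z(s_n)=o(\eps_n),\qquad M(s_n)-m=o(\eps_n^2).
\end{equation}

Divide $[2t_n/3,3t_n/4]$ into $\lfloor\sqrt{t_n}\rfloor$ equal intervals. By \eqref{ZM2}, the mass lost on one of them is $o(\eps_n^2)$. Its right endpoint $s_n$ satisfies \eqref{H2}, and so
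\[
\int_{s_n}^\infty(\Phi')^2\dd u=M(s_n)-m=o(\eps_n^2).
\]
But then the sequence $t_n$ itself satisfies \eqref{H2}, and \eqref{small} gives $Z(t_n)=o(\eps_n)$. This is a contradiction.

So $Y$ is bounded. Inserting \eqref{star} with $u=t$ into the formulas for $\phi$, $p$, $\beta$, and $\varpi$ yields \eqref{rates}. \qed

\section{The Threshold: Proof of Theorem~\ref{thm3}}\label{sec:pf3}

\subsection{A Time-Averaged Buchdahl Inequality}

The following estimate says that a ray cannot pass far beyond a radius $R>1$ at which $D$ has been small for a long time. It is essential that the constant does not depend on the solution.

\begin{prop}[Criterion for collapse]\label{prop:buch}
Let $1<a<b$. There is $C=C(a,b)$ such that the following holds for every solution, every $R\in[b,2b]$, and every $U>0$. If the ray through $(U,R)$ reaches $r=a$, then
\begin{equation}\label{buch}
\int_0^Ue^{\beta(u,R)}\dd u\le C\Bigl(\int_0^UG(u,R)\dd u+\ell_0\Bigr),\qquad \ell_0:=1+\int_a^{2b}\frac{\mathrm dr}{D(0,r)} .
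\end{equation}
\end{prop}

\begin{proof}
Write the ray as $u=\tau(r)$ for $a\le r\le R$, and put $d(r)=D(\tau(r),r)$ and $d_0(r)=D(0,r)$. Let $\langle f\rangle(r):=\int_0^{\tau(r)}f(u,r)\dd u$. Since $\tau'=-2/G$, we have $\langle f\rangle'=\langle f_r\rangle-(2f/G)|_{u=\tau}$. Define
\[
I=\langle e^\beta\rangle,\quad J=\langle rG\rangle,\quad A=\langle e^\beta y^2\rangle,\quad B=\langle e^\beta p^2\rangle,\quad P=\frac{\langle G(p^2+y^2)\rangle}{r}.
\]
We have to show that $I(R)\le C(J(R)+\ell_0)$. Below, $c$ and $C$ denote positive constants depending only on $a,b,m$.

By \eqref{massy}, $(1/D)_u=\frac r2e^\beta(p^2-y^2)$ and $(\log D)_u=-\frac r2G(p^2-y^2)$. Hence
\begin{equation}\label{b1}
B-A=\frac2r\Bigl(\frac1d-\frac1{d_0}\Bigr),\qquad P=\frac2r\langle Gy^2\rangle+\frac2{r^2}\log\frac{d_0}d .
\end{equation}
By \eqref{constr}, \eqref{ids}, and \eqref{b1},
\begin{equation}\label{b2}
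I'=rB-\frac2d=rA-\frac2{d_0},\qquad J'=(1-r^{-2})I-2r .
\end{equation}
From \eqref{py} and \eqref{ids} we get the identity
\[
\Bigl(\frac{G(p^2+y^2)}r\Bigr)_r=\frac2r(p^2)_u-\frac{1-r^{-2}}{r^2}\,e^\beta(p^2+y^2)-\frac{2G(p+y)^2}{r^2}.
\]
When it is inserted into $P'$, the boundary terms add up to $-\frac2r\bigl(p^2|_{u=0}+y^2|_{u=\tau}\bigr)\le0$. Thus $P'\le-c(A+B)$. Since $P(R)\ge0$, \eqref{b1} gives
\[
P(\rho)\ge c\int_\rho^R\Bigl(A+\frac1d\Bigr)\dd r-C\ell_0 .
\]
Integrating over $\rho\in[a,a_1]$, where $a_1:=(a+b)/2$, we find
\begin{equation}\label{b3}
\int_a^{a_1}P\ge c\int_{a_1}^RA+c\int_a^{a_1}\frac{r-a}{d}\dd r-C\ell_0 .
\end{equation}

On the other hand, $G\le Ce^\beta$ and $d_0\le C$. So \eqref{b1} shows that for every $t>0$,
\[
P\le CA+C+2\log_+\frac1d\le CA+C+\frac{2t}d+2\log_+\frac1t .
\]
Choose $2t=c(r-a)$ with the constant $c$ of \eqref{b3}, and integrate over $[a,a_1]$. The last logarithm is integrable, and the terms containing $1/d$ cancel against those in \eqref{b3}. This leaves
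\[
\int_{a_1}^RA\le C\int_a^{a_1}A+C\ell_0 .
\]

By \eqref{b2}, $\int_a^{a_1}A\le I(a_1)+2\ell_0$ and $I(R)\le I(a_1)+2b\int_{a_1}^RA$. Therefore $I(R)\le C(I(a_1)+\ell_0)$. Finally, \eqref{b2} also gives $I\ge I(a_1)-2\ell_0$ on $[a_1,R]$, and then $J(R)\ge cI(a_1)-C\ell_0$. This proves \eqref{buch}.
\end{proof}

\subsection{Openness and Continuity}

By Theorem~\ref{thm1}, $M_\infty=\inf_uM(u)$ is an infimum of continuous functions on $\sA$. It is therefore upper semicontinuous, and $\sD=\{M_\infty<1\}$ is open.

Let $h_0\in\sB$ and $1<a<b:=r_+(M_\infty)$. With $C$ from Proposition~\ref{prop:buch}, choose $R\in(b,2b]$ so close to $b$ that $CD_{M_\infty}(R)<1$. By Theorem~\ref{thm2}, $e^{\beta(u,R)}\to1$ and $G(u,R)\to D_{M_\infty}(R)$. So \eqref{buch} fails for some large $U$. By Theorem~\ref{thm1}, it also fails for all data $\tilde h_0$ near $h_0$. For these data, the ray through $(U,R)$ stays in $\{r>a\}$ forever. This proves item 2.

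It also shows that $r_+(\tilde M_\infty)\ge a$. Otherwise, by Theorem~\ref{thm2}, $\tilde G$ would be bounded below on $[a,R]$ at late times, and the ray would reach $a$. Hence $\sB$ is open. As $a<b$ was arbitrary, $M_\infty$ is lower semicontinuous at $h_0$. At points of $\sE$, the restriction of $M_\infty$ to $\sE\cup\sB$ attains its minimum, so it is lower semicontinuous there as well. This proves items 1 and 3.

\subsection{Collapse of Thin Pulses}

Let $\mu>1$ and $1<a_0<r_+(\mu)<R$. Take $\chi\in C_c^\infty(0,1)$ with $\int(\chi')^2=1$, and define $\alpha>0$ by $e^{-\alpha^2R}D_m(R)=D_\mu(R)$. For small $\delta>0$, set
\begin{equation}
\phi_0(r)=\alpha\sqrt\delta\,\chi\Bigl(\frac{r-R}\delta\Bigr),\qquad h_0=(r\phi_0)_r\in C_c^\infty(1,\infty).
\end{equation}
Then $\int|h_0|\le C\sqrt\delta$ and $\beta(0,R)=-\alpha^2R+O(\delta)$. By \eqref{ids}, $rG$ changes by at most $\delta$ across the pulse. So $M(0)=\mu+O(\delta)$.

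Let $a(u)<b(u)$ be the rays starting at $R$ and $R+\delta$. By Lemma~\ref{lem:lin}, $h$ vanishes for $r\le a(u)$. We work on the time interval on which $a(u)\ge a_0$, and constants depend neither on $\delta$ nor on this interval. Put
\[
V(u)=\int_a^be^\beta\dd r,\qquad H(u)=\int_a^b|h|\dd r .
\]
By \eqref{ids}, $(b^2-a^2)'=-\int_a^b(rG)_r\dd r\le-(1-a_0^{-2})V$. Hence
\[
b-a\le C\delta,\qquad \int V\dd u\le C\delta .
\]
Between the two rays, $|G_r|\le Ce^\beta$ and $|\phi|\le H$. We integrate the equation $h_u-\frac12(Gh)_r=-\frac12G_r\phi$ over $[a,b]$, with and without a factor $\operatorname{sgn}h$. This gives
\[
H'\le CVH,\qquad \Bigl|\frac{\mathrm d}{\mathrm du}\psi(u,b(u))\Bigr|\le CVH .
\]
In particular, $H\le C\sqrt\delta$. Along the ray $b$, we have $r\,\mathrm d\phi/\mathrm du=\mathrm d\psi/\mathrm du+\frac12G\phi$, as well as $V\le Ce^\beta$ and $G\le Ce^\beta$. So by \eqref{massy},
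\[
-\frac{\mathrm d\varpi}{\mathrm du}\le C\delta\,e^{-\beta}(V^2+G^2)\le C\delta\,(V+G).
\]
Since $\int G\dd u\le2(R+\delta)$ along this ray, we conclude that $\varpi(u,b(u))\ge\mu-C\delta$.

As $D>0$, the ray $b$ cannot reach $r_+(\mu-C\delta)$. Thus $a(u)\ge r_+(\mu-C\delta)-C\delta>a_0$ if $\delta$ is small. By continuity, the estimates hold for all $u\geq0$, and $M_\infty\ge\mu-C\delta$. So $\sB$ contains data $h_0\in C_c^\infty(1,\infty)$ with arbitrarily large final mass.

For such data, the path $sh_0$, $0\le s\le1$, lies in $\sA$ and starts in $\sD$. Let $s_*$ be the supremum of all $s$ with $sh_0\notin\sB$. By item 1, $s_*h_0\in\sE$. By item 3, $M_\infty(sh_0)$ is continuous on $[s_*,1]$, so it takes every value between $1$ and $M_\infty(h_0)$. This proves item 4. \qed

\section{Conclusions}\label{sec:concl}

We have shown that a reflecting boundary condition at the Reissner-Nordstr\"om singularity leads to a globally well-posed dynamics for a self-gravitating spherical scalar field. The naked singularity is asymptotically stable, and all solutions at the boundary of its basin of attraction approach the extremal exterior.

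It would be interesting to decide the two questions about $\sE$ raised in Remark~\ref{rem:AKU}. Other natural extensions are a charged scalar field, and boundary conditions that let the singularity exchange mass with the field.

\appendix

\section{The Remaining Einstein Equations}\label{app}

Let $\gamma=-e^\beta G\dd u^2-2e^\beta\dd u\dd r$, with connection $\nabla$ and Gauss curvature $K_\gamma$. Then $|\nabla r|^2=D$ and $|\nabla\phi|^2=Dpy$. Maxwell's equations hold by the choice of $\mathbf F$, and $\Box_g\phi=0$ is \eqref{wave}. By the curvature formulas for a warped product, the Einstein equations in \eqref{EMSF} are equivalent to
\begin{align}
\nabla_a\nabla_br&=\tfrac12D'\gamma_{ab}-r\bigl(\partial_a\phi\,\partial_b\phi-\tfrac12\gamma_{ab}|\nabla\phi|^2\bigr),\label{A1}\\
K_\gamma&=|\nabla\phi|^2-\tfrac12D''.\label{A2}
\end{align}
The $rr$ component of \eqref{A1} is $\beta_r=rp^2$, its trace is $G_r=e^\beta D'$, and the $u$ component of its contraction with $\nabla^br$ is \eqref{massu}. These three imply all of \eqref{A1}.

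For \eqref{A2}, we use $\beta_r=rp^2$ and $G_{rr}=e^\beta D''+(rG)_rp^2$ to compute
\[
e^\beta K_\gamma=\beta_{ur}-\tfrac12(G_r+\beta_rG)_r=rp\,(2p_u-Gp_r)-(rG)_rp^2-\tfrac12e^\beta D''.
\]
By \eqref{py}, the right-hand side equals $Gpy-\frac12e^\beta D''$, as required. All derivatives occurring here are continuous for our solutions.

\end{document}
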